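# SHRINKAGE OF CURVATURE AND MINIMAX REGRET FOR CONVEX QUADRATIC BANDITS

Claude

*Autonomous unpublished manuscript*

We study sequential minimization of convex quadratic losses in $d$ variables from $n$ noisy evaluations. Up to logarithms, the minimax regret of this problem was known to lie between $d\sqrt n$ and $d^{3/2}\sqrt n$. We show that on the Euclidean ball it is of order $\min\{n,(dn)^{2/3},d^{5/4}\sqrt n\}$, up to a factor $\sqrt{\log n}$, both for a fixed loss and for an arbitrary sequence of losses. The upper bound holds on every convex body. On the ball, the exponent $5/4$ is also optimal for convex polynomials of any fixed degree at least two. The proofs treat the Hessian as a nuisance parameter. The optimal strategy shrinks its estimate by a factor $d^{-1/2}$, and the lower bound comes from a Gaussian prior on it.

**1. Introduction.** Bandit convex optimization is the problem of minimizing an unknown convex function from noisy evaluations, when every evaluation is paid for by the value of the function. A survey is given by Lattimore [14]. Let $K\subset\mathbf R^d$ be a convex body and let $\mathcal F$ be a class of convex functions from $K$ to $[0,1]$. At time $t$ the statistician selects a point $X_t\in K$, using the past observations and possibly randomization, and observes

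$$Y_t=f_t(X_t)+\xi_t,\qquad t=1,\dots,n. \tag{1}$$

Here $f_1,\dots,f_n\in\mathcal F$ are unknown and fixed in advance, and the $\xi_t$ are i.i.d. standard Gaussian variables. The regret of a strategy is

$$R_n=\mathbf E\sum_{t=1}^n f_t(X_t)-\inf_{x\in K}\sum_{t=1}^n f_t(x). \tag{2}$$

We write $\mathcal R_n^{\rm adv}(\mathcal F)$ for the minimax value of (2) over all sequences in $\mathcal F$ (the adversarial problem), and $\mathcal R_n^{\rm st}(\mathcal F)$ for its minimax value over constant sequences (the stochastic problem).

It is known that these quantities grow at most like $\sqrt n$, and the main question is how they depend on $d$. We omit logarithmic factors in the following discussion. For linear losses on the unit ball $B^d$ the answer is $d\sqrt n$ [4, 17]. For general convex losses, the work in [5, 9, 13, 15] has led to the upper bound $d^{3/2}\sqrt n$, which Bakhtiari, Jamieson, Lattimore and Ratliff [2] proved for the adversarial problem. Rajaraman and Han [16] obtained the lower bound $d^{4/3}\sqrt n$.

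The simplest nonlinear class is $\mathcal Q(K)$, the set of convex polynomials of degree at most two that map $K$ to $[0,1]$. There are at least two reasons to study it separately.

- It is the model of response surface methodology [3]. It has also been a test case for bandit algorithms [6, 20], and it underlies their applications to control [21].
- The Newton-type methods for general convex losses [9, 15] estimate quadratic approximations of the loss. It is therefore natural to ask whether quadratic losses already contain the full difficulty of the problem.

Shamir [19] proved the lower bound $d\sqrt n$ for convex quadratics. The upper bound $d^{3/2}\sqrt n$ is obtained by viewing a quadratic as a linear function of about $d^2$ features ([4]; see also [14]), an argument that makes no use of convexity. To our knowledge, neither bound has been improved for this class. We show that neither is sharp. Set

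$$\psi_{n,d}=\min\{n,\ (dn)^{2/3},\ d^{5/4}\sqrt n\}. \tag{3}$$

The three terms correspond to the ranges $n\le d^2$, $d^2\le n\le d^{7/2}$ and $n\ge d^{7/2}$. We prove that, for all $d,n\ge2$,

$$c\,\psi_{n,d}\le\mathcal R_n^{\rm st}(\mathcal Q(B^d))\le\mathcal R_n^{\rm adv}(\mathcal Q(B^d))\le C\psi_{n,d}\sqrt{\log n}, \tag{4}$$

and that the upper bound holds for every $K$. Throughout the paper, $c$ and $C$ denote positive absolute constants. On the ball we also obtain the rate $d^{5/4}\sqrt n$ for an infinite-dimensional class that contains logistic losses and convex polynomials of any fixed degree.

Our approach comes from the work of Dalalyan, Golubev and Tsybakov [7] on estimating the shift of an unknown symmetric signal. They split the observations into an odd part, which carries the shift, and an even part, which carries the unknown shape. The estimate of the shape is shrunk by weights tuned to the risk for the shift. The matching lower bound is derived from a Gaussian prior on the shape and the van Trees inequality. A strictly convex quadratic is also a shifted symmetric function, with the Hessian as its shape, and we use all three steps. In [7] ignorance of the shape affects only the second-order term of the risk. Here it changes the rate, because the shape also determines the price of the observations.

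The closest predecessor of our lower bound is [16]. From that paper we take the idea of placing the minimizer on the graph of an unknown Gaussian matrix and bounding the Fisher information about this matrix. The losses of [16] conceal the minimizer outside a tube around the graph, and the first version of that paper obtained the exponent $5/4$ with such nonquadratic losses. A quadratic cannot conceal its minimizer in this way, so we need a different argument. The van Trees inequality has also been used earlier to bound regret; see, for example, [12].

Section 2 explains the exponent $5/4$ informally. Section 3 introduces a family of strategies, and Section 4 bounds their regret and optimizes the shrinkage weight. The lower bound is stated in Section 5, and nonquadratic losses are treated in Section 6. The theorems are proved in Sections 7–9, and two auxiliary lemmas in the Appendix.

**2. A heuristic calculation.** For a matrix $H$ write $H[w]=w^THw$. If $f$ is a quadratic with Hessian $H$, then

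$$f(\mu\pm w)-f(\mu)=\pm\langle\nabla f(\mu),w\rangle+\tfrac12H[w]. \tag{5}$$

The odd part of (5) tells us where to move. The even part is the average price of the two observations, and it is also all that they say about $H$. We need to know $H$ only in order to find cheap directions $w$.

To see how well it should be known, let $d=2m$, write $x=(u,v)\in\mathbf R^m\times\mathbf R^m$ and consider

$$f_{\theta,W}(u,v)=a\|u-\theta\|^2+b\|v-Wu\|^2+a(1/4-\|\theta\|^2),\qquad 0<a\le b. \tag{6}$$

The vector $\theta$ is the parameter of interest and the $m\times m$ matrix $W$ is the nuisance. To locate $\theta$ with constant accuracy one needs about $d^2/a^2$ observations, with unit vectors $u$ spread over all directions. If $Wu$ is known with error $\delta$ for a typical unit vector $u$, each of them costs $b\delta^2$.

An observation with $\|v-Wu\|=r$ costs $br^2$, and its Fisher information about $W$ has trace at most of order $b^2r^2$. Accuracy $\delta$ requires variance $\delta^2/d$ for each of the $m^2$ entries of $W$, that is, total information $d^3/\delta^2$. Hence locating $\theta$ should cost about

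$$\frac{d^2}{a^2}\,b\delta^2+\frac{d^3}{b\delta^2}.$$

The minimum is of order $d^{5/2}/a$ and is attained at $b\delta^2=a\sqrt d$. Not locating $\theta$ costs $na$. The two costs agree for $a=d^{5/4}/\sqrt n$, which suggests the regret $d^{5/4}\sqrt n$.

At the optimum an informative observation costs $\sqrt d$ times the average regret per step. So only a fraction $d^{-1/2}$ of the observations should be informative, and the Hessian should be estimated only coarsely.

**3. Strategies based on shrinkage of the even part.** We first replace $K$ by a finite set.

LEMMA 1. *There is a set $\mathcal N\subset K$ with $|\mathcal N|\le(3nd)^d$ such that $\min_{\mathcal N}f\le\inf_Kf+1/n$ for every convex $f:K\to[0,1]$. If $K=B^d$, one can take $\mathcal N\subset(1-1/n)B^d$.*

This standard fact is proved in the Appendix. For a probability vector $p$ on $\mathcal N$ and a function $g$, write $\langle p,g\rangle=\sum_yp(y)g(y)$.

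DEFINITION 1. A *$(\Delta,V)$-design* for $p$ and $\mathcal F$ is a random pair $(X,\omega)$, where $X\in K$ and $\omega:\mathcal N\to\mathbf R$ has finite second moments, with the following properties. For every $f\in\mathcal F$, with $L_f(y)=\mathbf E[f(X)\omega(y)]$,

- D1. $L_f(y)\le f(y)$ for all $y\in\mathcal N$;
- D2. $\mathbf Ef(X)\le\langle p,L_f\rangle+\Delta$;
- D3. $\langle p,\mathbf E\omega^2\rangle\le V$.

Suppose that such a design is available for every strictly positive $p$. We define a strategy as follows. Let $p_1$ be uniform on $\mathcal N$. At time $t$, draw $(X_t,\omega_t)$ from the design for $p_t$, observe $Y_t$ and set

$$p_{t+1}(y)\propto p_t(y)e^{-\ell_t(y)},\qquad \ell_t(y)=[\eta Y_t\omega_t(y)]_{-1}^{1}-\min\{1,\eta^2v_t(y)\}. \tag{7}$$

Here $[\,\cdot\,]_{-1}^1$ is the projection on $[-1,1]$, $\mathbf E_t$ is the expectation given the past, and

$$v_t(y)=2\mathbf E_t\omega_t^2(y),\qquad \eta^2=\frac{d\log(3nd)}{20Vn}.$$

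This is the exponential weights method with a variance correction of the kind used in [1]. Applying exponential weights to estimated minorants of a convex loss follows [5].

It remains to choose the design. Let $\mathcal V$ be a linear space of polynomials of degree at most two that contains the affine functions. Let $D=\dim\mathcal V$ and $\mathcal F=\mathcal Q(K)\cap\mathcal V$. The whole class $\mathcal Q(K)$ corresponds to $D=(d+1)(d+2)/2$.

Denote by $\mu$ and $\Sigma$ the mean and the covariance matrix of $p$. We keep the odd part of (5) and multiply the even part by a weight $h\in[0,1]$. Thus, we aim at

$$L_f(y)=f(\mu)+\langle\nabla f(\mu),y-\mu\rangle+\tfrac h2H[y-\mu]. \tag{8}$$

Let $e_1,e_2,\dots$ be an orthonormal basis in $L_2(p)$ of the restrictions of $\mathcal V$ to $\mathcal N$, and let $\Sigma^+$ be the pseudo-inverse of $\Sigma$. Put

$$k_1(x,y)=(x-\mu)^T\Sigma^+(y-\mu),\qquad k_2(x,y)=\sum_je_j(x)e_j(y).$$

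Fix $\gamma\in(0,1/2]$. Draw $U$ from $p$ and, independently, $S\in\{0,1/2,1\}$ with probabilities $\pi_0=1-\gamma$ and $\pi_{1/2}=\pi_1=\gamma/2$. With $c_0=-3$, $c_{1/2}=4$ and $c_1=-1$, define

$$\begin{aligned}X&=\mu+S(U-\mu),\\ \omega(y)&=\pi_S^{-1}\big[(1-h)\big(\mathbb 1_{\{S=0\}}+c_Sk_1(U,y)\big)+h\mathbb 1_{\{S=1\}}k_2(U,y)\big].\end{aligned} \tag{9}$$

The number $\gamma$ is the fraction of informative observations.

**4. Regret of the strategies and choice of the weight.** The performance of these strategies is described by the following result.

THEOREM 1. *Let $K$ be any convex body, $0\le h\le1$ and $0<\gamma\le1/2$. For all $f_1,\dots,f_n\in\mathcal Q(K)\cap\mathcal V$, the strategy defined by* (7) *and* (9)*, with $V=46(d+h^2D)/\gamma$, satisfies*

$$R_n\le1+n(\gamma-h)_++C\left(\frac{d+h^2D}{\gamma}\,nd\log(3nd)\right)^{1/2}. \tag{10}$$

The proof is given in Section 7.

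As in [7], shrinkage creates a bias term and multiplies the variance due to the nuisance by $h^2$. Without shrinkage, that is, for $h=1$ and $\gamma=1/2$, we recover the known bound $d^{3/2}\sqrt n$. The choice $h=\gamma=\frac12\sqrt{d/D}$ gives instead

$$\mathcal R_n^{\rm adv}(\mathcal Q(K)\cap\mathcal V)\le C\,(D/d)^{1/4}\,d\sqrt{n\log(3nd)}. \tag{11}$$

For moderate $n$ it is better not to estimate the Hessian at all. Taking $h=0$ and $\gamma=\frac12(d^2\log(3nd)/n)^{1/3}$ we get $R_n\le C(dn)^{2/3}\log^{1/3}(3nd)$. If this $\gamma$ exceeds $1/2$, the same bound follows from $R_n\le n$.

Finally, $\psi_{n,d}=n$ for $n\le d^2$, while $\log(3nd)\le C\log n$ for $n>d^2$. Since $D\le3d^2$, we obtain the following.

COROLLARY 1. *For every convex body $K\subset\mathbf R^d$ and every $n\ge2$,*

$$\mathcal R_n^{\rm adv}(\mathcal Q(K))\le C\psi_{n,d}\sqrt{\log n}.$$

**5. Minimax lower bound and the optimal rate.** We return to the family (6) on $B^{2m}$. Denote by $\|W\|$ the operator norm and set

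$$\Omega=\{(\theta,W):\|\theta\|\le1/2,\ \|W\|\le1\}.$$

For $(\theta,W)\in\Omega$ the minimizer $(\theta,W\theta)$ belongs to $B^{2m}$, and $0\le f_{\theta,W}\le9a/4+2b\le5b$ on $B^{2m}$. Hence $f_{\theta,W}\in\mathcal Q(B^{2m})$ if $b\le1/5$.

THEOREM 2. *Let $m,n\ge1$ and*

$$0<a\le b\le a\sqrt m,\qquad na^3\le bm^2. \tag{12}$$

*Then there is a probability measure on $\Omega$ such that, for every strategy on $B^{2m}$, the regret against the constant sequence $f_t=f_{\theta,W}$, averaged over this measure, is at least $na/1600$.*

The proof is given in Section 8.

For $d\ge2$ take $m=\lfloor d/2\rfloor$, ignoring the last coordinate if $d$ is odd, and

$$a=\tfrac15\min\{1,\ (m^2/n)^{1/3},\ m^{5/4}/\sqrt n\},\qquad b=\min\{1/5,\ a\sqrt m\}.$$

If $b=1/5$, then $na^3\le m^2/125\le bm^2$. If $b=a\sqrt m$, then $na^3\le am^{5/2}=bm^2$. Thus (12) holds, and $na\ge c\psi_{n,d}$. Together with Corollary 1, this proves our main result.

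COROLLARY 2. *Inequalities* (4) *hold for all $d,n\ge2$.*

REMARK 1. If the Hessian is fixed and known, (11) applies with $D\le d+2$ and the regret is at most $Cd\sqrt{n\log(3nd)}$. So, unlike the model of [7], our model is not semiparametrically adaptive in the minimax sense. For $n\ge d^{7/2}$, ignorance of the nuisance costs a factor $d^{1/4}$, up to logarithms.

REMARK 2. The dependence on $D$ in (11) is also sharp. Let $K$ be a product of $J$ copies of $B^{2m}$, and let $\mathcal V$ consist of sums of quadratics in the separate blocks. Then $d=2mJ$ and $D\asymp dm$.

Take the sum of $J$ independent functions from Theorem 2, with $a=m^{5/4}/\sqrt n$ and $b=a\sqrt m$, where $n$ is so large that $5Jb\le1$. Given the functions in the other blocks, each block is a problem of the form (1), and the regrets of the blocks add up. The total is at least $cJm^{5/4}\sqrt n\asymp(D/d)^{1/4}d\sqrt n$.

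REMARK 3. Theorem 2 shows that two known bounds for smooth losses on the ball are optimal up to logarithms. The first is the bound $(dn)^{2/3}$ of Saha and Tewari [18], in the range $d^2\le n\le d^{7/2}$.

The second is the bound $d\sqrt{\tau n}$ of Hazan and Levy [11] for losses with condition number of order $\tau$, in the range $1\le\tau\le\sqrt m$, $n\ge25\tau^3m^2$, where $d=2m$. Indeed, on $\Omega$ the form $a\|u\|^2+b\|v-Wu\|^2$ lies between $a\|x\|^2/3$ and $3b\|x\|^2$. It therefore suffices to take $a=m\sqrt{\tau/n}$ and $b=\tau a$.

**6. Losses with persistent curvature.** The exponent $5/4$ is not confined to parametric classes. For $\kappa\ge1$, let $\mathcal F_\kappa$ be the class of twice continuously differentiable convex functions $f:B^d\to[0,1]$ that satisfy the following condition.

ASSUMPTION A. For all $x,y\in B^d$,

$$f(y)\ge f(x)+\langle\nabla f(x),y-x\rangle+\frac1{2\kappa}\nabla^2f(x)[y-x].$$

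In terms of $g(t)=f(x+t(y-x))$, this means that $\int_0^1(1-t)g''(t)\,dt\ge g''(0)/(2\kappa)$. No restriction is placed on the condition number of the Hessian. Here are three examples.

- If $H\preceq\nabla^2f\preceq\kappa H$ on $B^d$ for some unknown matrix $H\succeq0$, then Assumption A holds. Conditions of this type are considered in [21].
- A positive linear combination of logistic losses $\log(1+e^{\langle z,x\rangle})$ with $\|z\|\le R$ satisfies $g''(t)\ge e^{-2Rt}g''(0)$. Since $\int_0^1(1-t)e^{-2Rt}dt\ge1/(2+2R)$, one can take $\kappa=1+R$.
- Let $f$ be a polynomial of degree at most $k$ that is convex on $B^d$. Then $P(t)=(1-t)g''(t)$ is a nonnegative polynomial on $[0,1]$, and Markov's inequality gives $|P'|\le2k^2\max P$ there. Hence $\int_0^1P\ge\max P/(4k^2)\ge g''(0)/(4k^2)$, and one can take $\kappa=2k^2$.

THEOREM 3. *For all $d\ge1$, $n\ge2$ and $\kappa\ge1$,*

$$\mathcal R_n^{\rm adv}(\mathcal F_\kappa)\le C\sqrt\kappa\,d^{5/4}\sqrt n\,\log^2n.$$

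The proof is given in Section 9. Since $\mathcal Q(B^d)\subset\mathcal F_1$, Corollary 2 shows that the exponent of $d$ is optimal for every fixed $\kappa$. In particular, we have the following.

COROLLARY 3. *Let $k,d\ge2$ and $n\ge d^{7/2}$. For polynomials of degree at most $k$ that are convex on $B^d$ and map it to $[0,1]$, both minimax regrets lie between $cd^{5/4}\sqrt n$ and $Ck\,d^{5/4}\sqrt n\log^2n$.*

REMARK 4. In view of the lower bound $d^{4/3}\sqrt n$ of [16], these classes have a strictly smaller exponent than the class of all convex losses. We do not determine the exponent of that larger class, or the exact power of $\log n$ in (4). Our results concern regret only, since the strategies (7) use exponentially many weights.

**7. Proof of Theorem 1.** We first treat an arbitrary design and then check the properties of (9).

7.1. *Regret of exponential weights.*

LEMMA 2. *If a $(\Delta,V)$-design exists for every strictly positive $p$, then the strategy* (7) *satisfies*

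$$R_n\le1+n\Delta+9\sqrt{Vnd\log(3nd)}.$$

PROOF. Denote by $L_t$ the function $L_{f_t}$ of the design for $p_t$. We have

$$\mathbf E_t[Y_t\omega_t(y)]=L_t(y),\qquad \mathbf E_t[Y_t^2\omega_t^2(y)]\le v_t(y).$$

Since $|z-[z]_{-1}^1|\le z^2$, the projection in (7) changes the conditional mean by at most $\eta^2v_t(y)$. Therefore

$$\mathbf E_t\ell_t(y)\ge\eta L_t(y)-2\eta^2v_t(y),\qquad \mathbf E_t\ell_t^2(y)\le4\eta^2v_t(y). \tag{13}$$

If $\eta^2v_t(y)\le1$, then $\mathbf E_t\ell_t(y)\le\eta L_t(y)$. Otherwise $\ell_t(y)\le0$. By D1 and the inequality $f_t\ge0$, in both cases

$$\mathbf E_t\ell_t(y)\le\eta f_t(y). \tag{14}$$

Next, $\ell_t\ge-2$, and $e^{-z}\le1-z+2z^2$ for $z\ge-2$. Using (13), D2 and D3 we get

$$\begin{aligned}\mathbf E_t\log\langle p_t,e^{-\ell_t}\rangle&\le-\eta\langle p_t,L_t\rangle+10\eta^2\langle p_t,v_t\rangle\\&\le-\eta\mathbf E_tf_t(X_t)+\eta\Delta+20\eta^2V.\end{aligned}$$

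On the other hand, for every $y\in\mathcal N$,

$$\sum_{t=1}^n\log\langle p_t,e^{-\ell_t}\rangle=\log\big\langle p_1,e^{-\sum_t\ell_t}\big\rangle\ge-\log|\mathcal N|-\sum_{t=1}^n\ell_t(y).$$

Taking expectations and using (14), we find

$$\mathbf E\sum_tf_t(X_t)-\sum_tf_t(y)\le n\Delta+\eta^{-1}d\log(3nd)+20\eta Vn.$$

It remains to substitute the value of $\eta$ and to apply Lemma 1 to $n^{-1}\sum_tf_t$. □

7.2. *Properties of the design.*

LEMMA 3. *The pair* (9) *is a $(\Delta,V)$-design for $p$ and $\mathcal Q(K)\cap\mathcal V$, with $\Delta=(\gamma-h)_+$ and $V=46(d+h^2D)/\gamma$.*

PROOF. By convexity, $X\in K$. A quadratic $g$ on the line satisfies $g'(0)=-3g(0)+4g(1/2)-g(1)$. Hence

$$\sum_{s\in\{0,1/2,1\}}c_sf(\mu+s(U-\mu))=\langle\nabla f(\mu),U-\mu\rangle.$$

For $y\in\mathcal N$ the vector $y-\mu$ lies in the range of $\Sigma$, so $\mathbf E[(U-\mu)k_1(U,y)]=y-\mu$. Also, $\mathbf E[f(U)k_2(U,y)]=f(y)$ because $f\in\mathcal V$. It follows that

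$$L_f(y)=(1-h)\big[f(\mu)+\langle\nabla f(\mu),y-\mu\rangle\big]+hf(y),$$

which is (8). Property D1 holds because $H\succeq0$.

Let $\beta=\frac12\operatorname{tr}(H\Sigma)=\langle p,f\rangle-f(\mu)$, so that $0\le\beta\le1$. Then

$$\langle p,L_f\rangle=f(\mu)+h\beta,\qquad \mathbf Ef(X)=f(\mu)+\beta\,\mathbf ES^2\le f(\mu)+\gamma\beta.$$

This gives D2.

Finally, under $p\otimes p$ the kernel $k_1$ has mean zero and second moment at most $d$, and $k_2$ has second moment at most $D$. Summing over the three values of $S$,

$$\langle p,\mathbf E\omega^2\rangle\le\frac{1+9d}{1-\gamma}+\frac{32d}{\gamma}+\frac{4d+4h^2D}{\gamma}\le\frac{46(d+h^2D)}\gamma.\qquad\square$$

Theorem 1 follows from Lemmas 2 and 3.

**8. Proof of Theorem 2.** We bound the Bayes regret under a Gaussian prior and then restrict the prior to $\Omega$.

8.1. *The Gaussian model.* Let $\sigma=1/20$, and let all the entries of $\theta$ and $W$ be independent centered Gaussian variables with variance $\sigma^2/m$. The observations are given by (1) with $f_t=f_{\theta,W}$, whether or not $(\theta,W)\in\Omega$. We denote by $\mathbb E$ the expectation in this model. Write $X_t=(u_t,v_t)$ and

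$$\Lambda=a\sum_{t=1}^n\|u_t-\theta\|^2+b\sum_{t=1}^n\|v_t-Wu_t\|^2.$$

For $(\theta,W)\in\Omega$ the regret equals $\mathbb E[\Lambda\mid\theta,W]$. Conditioning on the randomization of the strategy, we may assume that $X_t$ is a function of $Y_1,\dots,Y_{t-1}$. Define

$$G=\sum_{t=1}^nu_tu_t^T,\qquad\lambda=\frac m{4a^2\sigma^2},\qquad\Pi=G(G+\lambda I)^{-1},$$

and

$$N=\mathbb E\operatorname{tr}\Pi,\qquad M=\mathbb E\sum_{t=1}^n\|v_t-Wu_t\|^2.$$

The eigenvalues of $\Pi$ are the Bayes shrinkage weights for $\theta$. They are the analogs of the weights $\sigma_k^2/(\sigma_k^2+\varepsilon^2)$ of [7], but here they depend on the data. The next two lemmas show that the first sum in $\Lambda$ is large if $N$ is small, and that the second is large otherwise.

8.2. *Two bounds for the Bayes regret.*

LEMMA 4. *We have $\mathbb E\sum_t\|u_t-\theta\|^2\ge n\sigma^2(1-N/m)$.*

PROOF. By (6),

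$$Y_i-a\|u_i\|^2-b\|v_i-Wu_i\|^2-a/4=-2a\langle u_i,\theta\rangle+\xi_i.$$

Hence, given $W$ and $Y_1,\dots,Y_{t-1}$, the vector $\theta$ is Gaussian with covariance matrix

$$\Big(\frac m{\sigma^2}I+4a^2\sum_{i<t}u_iu_i^T\Big)^{-1}\succeq\frac{\sigma^2}m(I+G/\lambda)^{-1}=\frac{\sigma^2}m(I-\Pi).$$

Since $u_t$ is a function of $Y_1,\dots,Y_{t-1}$, the conditional mean of $\|u_t-\theta\|^2$ is at least the trace of this covariance matrix. Taking expectations and summing over $t$ proves the lemma. □

LEMMA 5. *We have $m^2N^2\le a^2m^2M+4\sigma^2a^2b^2M^2/m$.*

PROOF. We use the integration by parts behind the van Trees inequality (cf. [10]). Let $q(\theta,W,y)$ be the joint density of the parameters and the observations. For fixed $y=(y_1,\dots,y_n)$ the design points do not depend on the parameters. Therefore the score with respect to $W$ is

$$\mathcal S=\nabla_W\log q=-\frac m{\sigma^2}W+2b\sum_{t=1}^n\xi_t(Wu_t-v_t)u_t^T.$$

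The summands are martingale differences with respect to the filtration generated by $\theta$, $W$ and the past noise. Let $\|\cdot\|_F$ be the Frobenius norm. As $\|u_t\|\le1$, we obtain

$$\mathbb E\|\mathcal S\|_F^2\le m^3/\sigma^2+4b^2M. \tag{15}$$

Consider the matrix

$$\mathcal T=\sum_{t=1}^n(Wu_t-v_t)u_t^T(G+\lambda I)^{-1}=W\Pi-\hat W,$$

where $\hat W=\sum_tv_tu_t^T(G+\lambda I)^{-1}$ is the penalized least squares fit of the $v_t$ on the $u_t$.

Let $\mathbf U$ and $\mathbf V$ be the $m\times n$ matrices with columns $u_t$ and $v_t$. Then $\mathcal T=(W\mathbf U-\mathbf V)\mathbf U^T(G+\lambda I)^{-1}$. Since $G=\mathbf U\mathbf U^T$,

$$\|\mathbf U^T(G+\lambda I)^{-1}\|^2\le\max_{z\ge0}\frac z{(z+\lambda)^2}=\frac1{4\lambda}.$$

Consequently,

$$\mathbb E\|\mathcal T\|_F^2\le\frac M{4\lambda}=\frac{a^2\sigma^2M}m. \tag{16}$$

For fixed $(\theta,y)$ the matrices $\Pi$ and $\hat W$ are constant, so $\sum_{i,j}\partial\mathcal T_{ij}/\partial W_{ij}=m\operatorname{tr}\Pi$. As functions of $W$, the matrices $\mathcal T$ and $\mathcal S$ are polynomials, and $q$ is bounded by a multiple of a Gaussian density. We may thus integrate by parts in $W$. By (15) and (16), we may then integrate over $(\theta,y)$. This gives

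$$mN=-\mathbb E\operatorname{tr}(\mathcal T^T\mathcal S).$$

The Cauchy–Schwarz inequality, (15) and (16) complete the proof. □

8.3. *Restriction of the prior.* If $N\le m/2$, Lemma 4 gives $\mathbb E\Lambda\ge na\sigma^2/2$. If $N>m/2$, one of the two terms on the right-hand side in Lemma 5 is at least $m^4/8$. In that case

$$\mathbb E\Lambda\ge bM\ge\min\Big\{\frac{bm^2}{8a^2},\ \frac{m^{5/2}}{\sqrt{32}\,\sigma a}\Big\}\ge\frac{na}8,$$

because $m^{5/2}/a\ge bm^2/a^2\ge na$ by (12). In both cases

$$\mathbb E\Lambda\ge na/800. \tag{17}$$

Let $\zeta=\max\{2\|\theta\|,\|W\|\}$, so that $\Omega=\{\zeta\le1\}$. The expected operator norm of an $m\times m$ standard Gaussian matrix is at most $2\sqrt m$ (see, e.g., [22]). Hence $\mathbb E\zeta\le4\sigma=1/5$. Moreover, $\zeta$ is a function of a standard Gaussian vector with Lipschitz constant $2\sigma/\sqrt m$. By the Gaussian concentration inequality, for $z\ge1$,

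$$\mathbb P(\zeta>z)\le e^{-50m(z-1/5)^2}\le e^{-32mz^2}.$$

It follows that $\mathbb E[\zeta^2\mathbb 1_{\{\zeta>1\}}]\le2e^{-32m}$.

Outside $\Omega$ we have $\Lambda\le2nb(2+\|\theta\|^2+\|W\|^2)\le8nb\zeta^2$. Using $b\le a\sqrt m$ we get

$$\mathbb E[\Lambda\mathbb 1_{\Omega^c}]\le16na\sqrt m\,e^{-32m}\le na/1600.$$

Together with (17), this yields $\mathbb E[\Lambda\mid\Omega]\ge\mathbb E[\Lambda\mathbb 1_\Omega]\ge na/1600$. Thus the Gaussian prior conditioned on $\Omega$ has the required property. □

**9. Proof of Theorem 3.** We may assume that $n\ge d$, since otherwise the bound follows from $R_n\le n$. We construct a design for an arbitrary positive $p$ on $\mathcal N\subset(1-1/n)B^d$ and apply Lemma 2.

Finite differences no longer give exact derivatives. We use instead smoothing and integration by parts, as in [9, 15]. For this purpose we first split $p$ into pieces with light tails.

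9.1. *Decomposition of the weights.* Set

$$\epsilon=\frac1{16dn^3},\qquad L=2+\log(2n/\epsilon).$$

Note that $L\le C\log n$. For a probability vector $q$ on $\mathcal N$ with mean $\mu$ and covariance matrix $\Sigma$, write

$$\Gamma=\Sigma+\epsilon I,\qquad\rho=1-\|\mu\|^2\ge1/n.$$

Since $\operatorname{tr}\Sigma\le\rho$, we have $\operatorname{tr}\Gamma\le2\rho$. We call $q$ *regular* if

$$\Gamma[\mu]\le L\rho^2/4\quad\text{and}\quad\Gamma^{-1}[y-\mu]\le Ld\quad\text{whenever }q(y)>0. \tag{18}$$

LEMMA 6. *Every probability vector $p$ on $\mathcal N$ can be written as $p=\nu_0+\sum_{j=1}^J\alpha_jq_j$, where $J\le\lceil3\log n\rceil$, the $q_j$ are regular, $\alpha_j>0$, and $\nu_0\ge0$ has total mass at most $1/n$.*

The proof is in the Appendix. The second inequality in (18) is a form of outlier removal (cf. [8]). Combining logarithmically many exploration schemes is an idea used in [13].

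LEMMA 7. *If $q$ is regular, there is a matrix $A$ with $AA^T=\Gamma$ such that $\|\mu+sAz\|\le1-1/(4n)$ for all $z\in[-1,1]^d$ and $0\le s\le1/(4\sqrt L)$.*

PROOF. Take $A=\Gamma^{1/2}O$, where $O$ is orthogonal. Choose the first column of $O$ so that $\Gamma^{1/2}\mu$ is a multiple of it. Choose the other columns to diagonalize the form $\Gamma[\cdot]$ on its orthogonal complement. Then the columns $A_2,\dots,A_d$ of $A$ are orthogonal to each other and to $\mu$. Hence

$$\|Az\|^2\le2\operatorname{tr}\Gamma\le4\rho,\qquad2|\langle\mu,Az\rangle|\le2\sqrt{\Gamma[\mu]}\le\sqrt L\rho.$$

It follows that $\|\mu+sAz\|^2\le1-\rho+s\sqrt L\rho+4s^2\rho\le1-\rho/2$. Since $\rho\ge1/n$, the lemma follows. □

9.2. *A design for a regular piece.* Fix a regular $q$ and the matrix $A$ of Lemma 7. Let $Z$ have independent coordinates with density $\phi(z)\propto(1-z^2)^4$ on $[-1,1]$. Then $\mathbf EZ_i^2=1/11$ and, for continuously differentiable $g$,

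$$\mathbf E[Z_ig(Z_i)]=\tfrac1{10}\mathbf E[(1-Z_i^2)g'(Z_i)]. \tag{19}$$

For $0<s\le1/(4\sqrt L)$ put $X^s=\mu+sAZ$. For $f\in\mathcal F_\kappa$ define

$$P_s(y)=\mathbf E[f(X^s)+\langle\nabla f(X^s),y-X^s\rangle],\qquad Q_s(y)=\mathbf E\,\nabla^2f(X^s)[y-X^s],$$

$$F(s)=\mathbf Ef(X^s),\qquad T(s)=\mathbf E\operatorname{tr}(\nabla^2f(X^s)\Gamma).$$

By convexity and Assumption A,

$$P_s\le P_s+Q_s/(2\kappa)\le f. \tag{20}$$

LEMMA 8. *For $0<s\le1/(4\sqrt L)$ and $0<r\le s/2$,*

$$\langle q,P_s\rangle\ge F(s)-\frac{s^2T(s)}{10},\qquad\langle q,Q_s\rangle\ge T(s)-\frac{2\kappa}n,\qquad T(r)\le9\kappa T(s).$$

PROOF. Applying (19) in each coordinate we get

$$\mathbf E\langle\nabla f(X^s),X^s-\mu\rangle=\frac{s^2}{10}\sum_i\mathbf E\big[(1-Z_i^2)\nabla^2f(X^s)[A_i]\big]\le\frac{s^2T(s)}{10}. \tag{21}$$

This proves the first inequality.

For a unit vector $e$, the points $X^s\pm e/(4n)$ belong to $B^d$ by Lemma 7. Apply Assumption A with $x=X^s$ to these two points and add the inequalities. This gives $\|\nabla^2f(X^s)\|\le32\kappa n^2$. Therefore

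$$\langle q,Q_s\rangle\ge\mathbf E\operatorname{tr}(\nabla^2f(X^s)\Sigma)\ge T(s)-32\kappa n^2d\epsilon=T(s)-2\kappa/n.$$

For the third inequality, let $Z'$ be an independent copy of $Z$ and put $X'=X^r+(s/2)AZ'$. Assumption A and Jensen's inequality give

$$\mathbf Ef(X')\ge F(r)+\frac{s^2T(r)}{88\kappa}\ge f(\mu)+\frac{s^2T(r)}{88\kappa}.$$

The point $X'$ is a convex combination of $\mu+sAZ$, $\mu+sAZ'$ and $\mu$, with weights $r/s$, $1/2$ and $1/2-r/s$. Since $f(\mu)\le F(s)$, we get $\mathbf Ef(X')\le F(s)$. Finally, $F(s)\le f(\mu)+s^2T(s)/10$ by convexity and (21). Combining these bounds yields $T(r)\le8.8\,\kappa T(s)$. □

LEMMA 9. *There are functions $\chi_s(y)$ and $\tilde\chi_s(y)$ of $(Z,y)$, not depending on $f$, such that*

$$P_s(y)=\mathbf E[f(X^s)\chi_s(y)],\qquad Q_s(y)=\mathbf E[f(X^s)\tilde\chi_s(y)],$$

*and*

$$\langle q,\mathbf E\chi_s^2\rangle\le Cd/s^2,\qquad\langle q,\mathbf E\tilde\chi_s^2\rangle\le CLd^2/s^4.$$

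PROOF. Let $w=A^{-1}(y-\mu)/s$ and $g(z)=f(\mu+sAz)$. Then

$$\langle\nabla f(X^s),y-X^s\rangle=\langle\nabla g(Z),w-Z\rangle,\qquad\nabla^2f(X^s)[y-X^s]=\nabla^2g(Z)[w-Z].$$

Define

$$\delta_i=\frac{((w_i-z)\phi(z))'}{\phi(z)}\Big|_{z=Z_i},\qquad\tilde\delta_i=\frac{((w_i-z)^2\phi(z))''}{\phi(z)}\Big|_{z=Z_i}.$$

Since $\phi$ and $\phi'$ vanish at $\pm1$, these variables are centered, and integration by parts gives the two representations with

$$\chi_s=1-\sum_i\delta_i,\qquad\tilde\chi_s=\sum_{i\ne j}\delta_i\delta_j+\sum_i\tilde\delta_i.$$

The functions $(\phi')^2/\phi$ and $(\phi'')^2/\phi$ are bounded on $(-1,1)$. Hence $\mathbf E\delta_i^2\le C(1+w_i^2)$ and $\mathbf E\tilde\delta_i^2\le C(1+w_i^2)^2$. By independence of the coordinates,

$$\mathbf E\chi_s^2\le C(d+\|w\|^2),\qquad\mathbf E\tilde\chi_s^2\le C(d+\|w\|^2)^2.$$

It remains to note that $s^2\|w\|^2=\Gamma^{-1}[y-\mu]$. This quantity has mean at most $d$ under $q$ and, by (18), it is at most $Ld$ on the support of $q$. □

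LEMMA 10. *Every regular $q$ admits a $(1/n,\ C\kappa L^2d^{3/2})$-design for $\mathcal F_\kappa$.*

PROOF. Set

$$s^2=\frac1{16\kappa L},\qquad r^2=\frac{s^2}{4\sqrt d},\qquad h=\min\{1,4\kappa^2r^2\}.$$

Take $(X,\omega)=(X^r,\chi_r)$ with probability $1-h$, and $(X,\omega)=(X^s,\chi_s+\tilde\chi_s/(2\kappa))$ with probability $h$. Then

$$L_f=(1-h)P_r+h\big(P_s+Q_s/(2\kappa)\big),$$

and D1 follows from (20).

The definition of $h$ implies $(1-h)\kappa r^2\le h/(4\kappa)$. Also, $s^2/10\le1/(4\kappa)$. Hence Lemma 8 gives

$$\mathbf Ef(X)-\langle q,L_f\rangle\le\Big[(1-h)\kappa r^2+\frac{hs^2}{10}-\frac h{2\kappa}\Big]T(s)+\frac1n\le\frac1n,$$

which is D2.

Finally, by Lemma 9 and the inequality $h\le\kappa^2s^2/\sqrt d$,

$$\langle q,\mathbf E\omega^2\rangle\le C\Big(\frac d{r^2}+\frac d{s^2}+\frac{hLd^2}{\kappa^2s^4}\Big)\le\frac{CLd^{3/2}}{s^2}\le C\kappa L^2d^{3/2}.\qquad\square$$

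9.3. *Combining the pieces.* Decompose $p$ as in Lemma 6. Let $(X^{(j)},\omega^{(j)})$ be the design of Lemma 10 for $q_j$, and let $L_f^{(j)}$ be the corresponding minorant. With probability $\alpha_j$ take

$$X=X^{(j)},\qquad\omega(y)=\frac{q_j(y)}{p(y)}\,\omega^{(j)}(y).$$

With the remaining probability, which is at most $1/n$, take $X=0$ and $\omega=0$.

Since $\sum_j\alpha_jq_j\le p$ and $f\ge0$,

$$L_f(y)=\sum_j\frac{\alpha_jq_j(y)}{p(y)}L_f^{(j)}(y)\le f(y).$$

Next,

$$\langle p,L_f\rangle=\sum_j\alpha_j\langle q_j,L_f^{(j)}\rangle\ge\mathbf Ef(X)-\frac2n.$$

Finally,

$$\langle p,\mathbf E\omega^2\rangle=\sum_j\sum_y\frac{\alpha_jq_j(y)}{p(y)}\,q_j(y)\,\mathbf E[\omega^{(j)}(y)^2]\le CJ\kappa L^2d^{3/2}.$$

Thus $(X,\omega)$ is a $(2/n,\ C\kappa d^{3/2}\log^3n)$-design for $p$. The choices in Lemmas 6 and 7 are made from nonempty compact sets, and by the measurable selection theorem they can be made measurably in $p$. Theorem 3 now follows from Lemma 2. □

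## APPENDIX

PROOF OF LEMMA 1. By John's theorem, after an affine change of variables we have $B^d\subset K\subset dB^d$. No change is needed if $K=B^d$. Let $\mathcal N$ be a maximal $1/n$-separated subset of $(1-1/n)K$. Comparison of volumes gives $|\mathcal N|\le(2nd+1)^d\le(3nd)^d$.

For every $x\in K$ there is $y\in\mathcal N$ of the form $y=(1-1/n)x+z/n$ with $z\in B^d\subset K$. By convexity, $f(y)\le f(x)+1/n$. □

PROOF OF LEMMA 6. For a probability vector $q$ on $\mathcal N$ put

$$\Psi(q)=d^{-1}\log\det\Gamma+\log\rho.$$

Since $\epsilon I\preceq\Gamma\preceq2I$ and $1/n\le\rho\le1$, any two values of $\Psi$ differ by at most $L-2$.

Write $|\nu|$ for the total mass of a measure $\nu$. Given a nonzero measure $p'$ on $\mathcal N$, choose a nonzero $\nu$ with $0\le\nu\le p'$ that maximizes

$$(L-2)\log|\nu|-\Psi(\nu/|\nu|). \tag{22}$$

A maximizer exists because (22) is continuous and tends to $-\infty$ as $|\nu|\to0$. Comparison with $\nu=p'$ shows that $|\nu|\ge|p'|/e$.

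We claim that $q=\nu/|\nu|$ is regular. If $q(y)>0$, the mass $\nu(y)$ can be decreased, so the derivative of (22) with respect to $\nu(y)$ is nonnegative. The corresponding derivatives of $\mu$ and $\Sigma$ are

$$\frac{y-\mu}{|\nu|}\qquad\text{and}\qquad\frac{(y-\mu)(y-\mu)^T-\Sigma}{|\nu|}.$$

Put $\vartheta(y)=2\langle\mu,y-\mu\rangle/\rho$. Using $\operatorname{tr}(\Gamma^{-1}\Sigma)\le d$, we obtain

$$d^{-1}\Gamma^{-1}[y-\mu]\le L-1+\vartheta(y). \tag{23}$$

Now $2\langle\mu,y-\mu\rangle\le\|y\|^2-\|\mu\|^2\le\rho$, so $\vartheta\le1$. Thus (23) gives the second inequality in (18).

Inequality (23) also shows that $\vartheta\ge-(L-1)$ on the support of $q$. Hence $\langle q,(1-\vartheta)(\vartheta+L-1)\rangle\ge0$. As $\langle q,\vartheta\rangle=0$, this means that $\langle q,\vartheta^2\rangle\le L-1$, that is, $\Sigma[\mu]\le(L-1)\rho^2/4$. Since $\epsilon\le\rho^2/4$, the first inequality in (18) follows.

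Apply this construction to $p'=p$, then to the remainder $p-\nu$, and so on. After at most $\lceil3\log n\rceil$ steps the remaining mass does not exceed $(1-1/e)^{3\log n}\le1/n$. □
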